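\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theo}{Theorem}
\newtheorem{pkt}{}[section]
\newcommand{\bpk}{\begin{pkt}\rm }
\newcommand{\epk}{\end{pkt}}
\newcommand{\bt}{\begin{Theo}}
\newcommand{\et}{\end{Theo}}
\newcommand{\hd}[1]{\par\medskip\noindent{\bf #1}\ }
\newcommand{\pf}{\par\smallskip\noindent{\bf Proof}\ }
\newcommand{\qed}{\ $\Box$\par\medskip}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\OO}{{\cal O}}
\newcommand{\CC}{{\cal C}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\inv}{^{-1}}

\begin{document}
\title{Higher-dimensional Zariski geometries and their non-classical points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hrushovski and Zilber suggested in 1993 that a very ample Zariski geometry of any dimension is an algebraic space. We show that this is true in codimension one, and false in every dimension $d\ge 2$ and every characteristic. In dimension two we determine the exceptions: each has a single non-algebraic point, obtained by collapsing a curve of self-intersection zero no multiple of which moves. We also construct non-classical Zariski geometries on compact real manifolds, answering a problem of Zilber.
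\end{abstract}

\section{Introduction}

Zariski geometries, due to Hrushovski and Zilber [HZ0], [HZ], axiomatise the Zariski topologies on the powers of a smooth variety. In dimension one the axioms capture algebraic geometry. A very ample Zariski curve is a smooth algebraic curve, and an ample one is a finite cover of such a curve. The covers need not be algebraic. Two series of them are studied in [Z2], where they are represented by operator algebras and shown to converge to $U(1)$-gauge fields. That paper also asks which Zariski structures are definable in the reals, and asks for new ones definable in $\R_{an}$ as smooth real manifolds.

Much less is known in higher dimension. According to [HZ0], section 1, if a Zariski geometry $X$ carries a family of curves which joins any two points and separates any two, then a dense open subset of $X$ is an algebraic variety. The authors add that the whole of $X$ is probably an algebraic space in the sense of Artin, and they leave this unproved. It would be the extension of their main theorem to all dimensions. We know of no later proof or counterexample; recent work on very ampleness, such as [CH], concerns definable sets rather than closed ones.

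Our first main theorem states that the expectation is false, even for complete geometries. The simplest counterexample is easy to describe. Blow up nine general points of a plane cubic and collapse the cubic to a point. The cubic has self-intersection zero, so the result is not an algebraic space. Nevertheless the dimension theorem holds in all its Cartesian powers. This geometry is interpretable in the field, so the phenomenon is different from that of the covers in [HZ] and [Z2].

Section 3 shows how much of the expectation survives. In any dimension $X$ is a smooth variety outside a closed set of codimension two. A surface is either a normal algebraic space, or is obtained from one by collapsing exactly one curve, which we call {\em parabolic}. The conditions defining parabolic curves are necessary and sufficient. We do not obtain a classification in dimension three or more.

The final section turns to the reals. We construct a counterexample of dimension three which is a compact semialgebraic set homeomorphic to a smooth manifold. Its reductions modulo primes are projective varieties. Hence no further first-order axioms which hold in presmooth projective varieties can exclude it. We then show that the gauge field found in [Z2] as a classical limit gives, on a torus, a non-classical Zariski geometry whose universe is a compact real analytic manifold. This answers Problem (iii) of [Z2], section 2. Structures of Zariski type on almost complex manifolds were considered earlier in [Ks].

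Several ingredients are well known. The nine-point surface is the standard example of a nef curve which does not move; see [BPW] for its complement, and [T] for the use of the Hodge index theorem on disjoint divisors. Lemma 1 of \ref{param} is a form of the theory of finite coverings in [Z0]. Obstructions to contracting a divisor along a fibration appear in [A3] and [Fj], and the idea of removing them by Frobenius comes from [A1] and [K]. As an abstract structure, our last example is a relative of the quantum geometries of [Z1].

\section{Non-algebraic Zariski surfaces}

\bpk\label{defs} {\bf Definitions.}
We follow [Z0], chapter 3. A {\em Zariski structure} is a set $X$ with a Noetherian topology on each $X^n$ and a dimension for nonempty constructible sets. Diagonals are closed, maps whose coordinates are constants or projections are continuous, and projections of constructible sets are constructible. Points have dimension $0$, and the dimension of a finite union is the maximum of the dimensions. For irreducible locally closed $Z$ and a projection $\pr$ one requires:

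\smallskip
(SI) proper closed subsets of $Z$ have smaller dimension;

(AF) every nonempty fibre of $Z\to\pr Z$ has dimension at least $\dim Z-\dim\pr Z$, with equality over a dense open subset of $\pr Z$.

\smallskip
The structure is {\em complete} if projections are closed maps. We call it a {\em Zariski geometry} if $X$ is irreducible and {\em presmooth}:

\smallskip
(PS) for irreducible closed $Z\subseteq X^n$, every component of $Z\cap\{x_i=x_j\}$ has dimension at least $\dim Z-\dim X$.

\smallskip
In all our examples the dimension is the Krull dimension, as in [HZ0]. A {\em curve} in $X$ is an irreducible closed set of dimension one. We say that $X$ is {\em very ample} if among the fibres of some irreducible closed subset of $X^m\times X$ there are, for any two points, a curve containing both and a curve containing exactly one.

Varieties are irreducible and defined over an algebraically closed field $k$. Algebraic spaces are reduced and of finite type. Both are identified with their sets of $k$-points.
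\epk

\bpk\label{class} {\bf Classical points.}
We shall use the following observation.

\smallskip
(E) {\em Let $U$ be a variety of positive dimension. Every point of an algebraic space $V$ has an \'etale neighbourhood which is a locally closed subset of some $U^m$.}

\smallskip
Indeed, we may assume that $V\subseteq\A^r$ with $r=m\dim U$. Some open subset of $U^m$ has an \'etale map to $\A^r$. After a translation the image contains the given point, and we take the preimage of $V$.

Call a point $a$ of a Zariski geometry $X$ {\bf classical} if for every nonempty open $U\subseteq X$ there is an irreducible locally closed $Z\subseteq X\times U^m$ such that $\dim Z=\dim X$, the projections of $Z$ to $X$ and to $U^m$ have finite fibres, and $a$ is in the image of the first. This notion is invariant under isomorphisms. Every point of an irreducible algebraic space is classical: take a component of the graph of a neighbourhood given by (E).

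\hd{Remark} Suppose a compact complex space is isomorphic to a Zariski geometry in which a dense open subset is a variety. Every infinite field interpretable in a compact complex space is definably isomorphic to $\C$ (see [Mo]). So the space is Moishezon, and hence is an algebraic space [A3].
\epk

\bpk\label{quot} {\bf Quotients.}
Let $Y$ be an irreducible algebraic space, $E\subsetneq Y$ a closed subset and $E\to B$ a proper surjective morphism. Put $X=(Y\setminus E)\sqcup B$, with the natural map $f:Y\to X$. For an algebraic space $T$, call a subset of $X^n\times T$ closed if its preimage in $Y^n\times T$ is closed.

The equivalence relation of $f$ is proper over $Y$, so $Y^n\times T\to X^n\times T$ is a closed map. The set $X^n$ is stratified by products of copies of $Y\setminus E$ and $B$, and each stratum carries its usual topology. Thus constructible sets and their dimensions have the usual meaning. An irreducible closed $Z\subseteq X^n\times T$ is the image of an irreducible closed subset of $Y^n\times T$ of the same dimension. This gives (SI), and shows that the dimension is the Krull dimension. So all the axioms hold, except possibly (PS) and the inequality in (AF). If $Y$ is complete, so is $X$.

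Suppose $Y$ is smooth and projective, and at most one fibre of $f$ has codimension one. Consider the complete intersection curves of a fixed large degree in $Y$. A general one through two given points is irreducible. A general one through a given point avoids any given closed set of codimension at least two not containing that point. So their images join and separate any two points of $X$. The family can be parametrised inside $X$, since every affine space is the image of an open subset of some $(Y\setminus E)^m$ (use the difference of two dominant maps). Hence $X$ satisfies the condition of very ampleness.
\epk

\bpk\label{constr}
\bt\label{main}
Let $k$ be an algebraically closed field which is not algebraic over a finite field, and let $d\ge2$. There is a complete very ample Zariski geometry of dimension $d$, birational to $\PP^d_k$, which is isomorphic neither to an algebraic space nor to a compact complex space.
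\et

\hd{The construction}

Let $Y$ be a smooth projective surface. Call a nonzero effective divisor $F=\sum n_jF_j$ with connected support {\bf parabolic} if
\begin{enumerate}
\item $F\cdot F_j=0$ for all $j$;
\item every regular function on $Y\setminus F$ is constant, that is $h^0(mF)=1$ for all $m\ge0$;
\item the Albanese variety of $Y$ is trivial.
\end{enumerate}
We use the same letter for a divisor and its support.

For example, choose distinct points $p_1,\dots,p_9$ on a smooth plane cubic so that the line bundle $L=\OO(3)(-\sum p_i)$ on the cubic has infinite order. This is possible by the assumption on $k$. Let $Y$ be the blow-up of the plane at these points and $F$ the strict transform of the cubic. Then $\OO(F)|_F=L$, and no positive power of $L$ has a nonzero section. So $h^0(mF)=1$ by induction on $m$, and $F$ is parabolic.

Let $F\subset Y$ be parabolic. Let $Y'$ be an algebraic space obtained from $Y$ by contracting some curves disjoint from $F$ to normal points, and removing a closed set disjoint from $F$. (Theorem \ref{main} needs only $Y'=Y$.) We write
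$$X=Y'/F=(Y'\setminus F)\cup\{\infty\}$$
for the quotient which collapses $F$ to a point. Blowing up points of $F$ and taking the total transform does not change $X$. So we assume that the $F_j$ are smooth.

The divisor $F$ is nef. Call an irreducible curve $C\subset Y$ {\em $F$-trivial} if $F\cdot C=0$. Such a curve either lies in $F$ or is disjoint from $F$. We write $\equiv$ for numerical equivalence and use the Hodge index theorem in the following form.

\smallskip
(HI) {\em On a smooth projective surface, if $D\not\equiv0$ is nef, $D\cdot D'=0$ and $D'^2\ge0$, then $D'\equiv\mu D$ for some $\mu$.}

\hd{Lemma} {\em (i) An effective divisor numerically proportional to $F$ is a rational multiple of $F$.

(ii) There are only finitely many $F$-trivial curves.}

\pf By condition 3, numerically equivalent divisors have linearly equivalent multiples. So (i) follows from condition 2.

If infinitely many curves were disjoint from $F$, their classes would be linearly dependent. This gives nonzero effective divisors $D\equiv D'$, disjoint from $F$ and without common components. Then $D^2=D\cdot D'\ge0$, so $D\equiv\mu F$ by (HI). This contradicts (i).\qed
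\epk

\bpk\label{key} {\bf Subvarieties near a fibre.}
In this paragraph $W\subseteq Y^n\times\PP^r$ is a closed subvariety, with projections $g_1,\dots,g_n$ to $Y$ and $h$ to $\PP^r$. We assume that no $g_i$ maps $W$ into $F$, and that for a certain $t\in\PP^r$ the set
$$\Phi=W\cap(F^n\times\{t\})$$
is nonempty. Let $H$ be the hyperplane class and put
$$N=g_1^*F+\dots+g_n^*F+h^*H.$$
Each summand is nef, and is numerically trivial on $\Phi$.

\hd{Lemma 1} {\em If $\Phi$ contains a connected component of a fibre of a morphism $\psi:W\to V$, then $\psi$ is generically finite onto its image.}

\pf First, curves of $N$-degree zero do not pass through a general point of $W$. Indeed, $h$ is constant on such a curve, so some $g_i$ maps it onto an $F$-trivial curve. There are finitely many $F$-trivial curves. None contains $g_i(W)$, which meets $F$ and does not lie in $F$.

Now normalise $W$ and pass to the Stein factorisation. We may then assume that a whole fibre $\psi\inv(v)$ lies over $\Phi$. Suppose the general fibre has positive dimension. Join a general point $w$ to a point of $\psi\inv(v)$ by an irreducible curve $C$. Some component of $\psi\inv(\psi(C))$ containing $C$ has dimension at least two. So there is an irreducible surface $S$ with $C\subset S\subseteq\psi\inv(\psi(C))$. The fibres of the normalisation of $S$ over the normalisation of $\psi(C)$ are numerically equivalent, and one of them has $N$-degree zero. Hence $w$ lies on a curve of $N$-degree zero, a contradiction.\qed

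The next lemma is the heart of the proof.

\hd{Lemma 2} {\em Let $n\ge2$, let $G=(g_1,g_2):W\to Y\times Y$, and let $\Delta$ be the diagonal of $Y\times Y$. If $\Phi$ is open in $G\inv(\Delta\cup(F\times F))$, then $\dim W\le2$.}

\pf The set $\Phi$ contains a connected component of a fibre of $G$. So $G$ is generically finite by Lemma 1, and $\dim W\le4$. Put $A=g_1^*F$ and $B=g_2^*F$. Then $\Phi$ is a union of connected components of $A\cap B$. If $\dim W=4$, then $\dim\Phi\ge2$, and a general hyperplane section of $W$ satisfies the same hypotheses. So it suffices to derive a contradiction from $\dim W=3$.

Choose an open $W^0\subseteq W$ with $W^0\cap G\inv(\Delta\cup(F\times F))=\Phi$. Since $Y\times Y$ is smooth, a $1$-cycle $\alpha$ on $F\times F$ has a refined intersection product with $W^0$ along $G$ ([Fu], 8.1). It is a class of $0$-cycles on the complete set $\Phi$. Let $\lambda(\alpha)$ be its degree. This number depends only on the class of $\alpha$ modulo algebraic equivalence on $F\times F$ ([Fu], 10.3). As $F$ is connected, $\lambda(F_j\times y)$ and $\lambda(y\times F_j)$ do not depend on the point $y\in F$.

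Let $\Delta_j$ be the diagonal of $F_j\times F_j$. We compute $\sum n_j\lambda(\Delta_j)$ in two ways.

\medskip
Claim 1. {\em $\sum n_j\lambda(\Delta_j)=0$.}

The cycle $\sum n_j\Delta_j$ is the intersection of $\Delta$ with the divisor $F\times Y$. So the sum is the degree of $A$ on the refined product of $W^0$ with $\Delta$. This product is a class of $1$-cycles on $W^0\cap G\inv(\Delta)\subseteq\Phi$, where $A$ is numerically trivial.

\medskip
Claim 2. {\em Let $S$ be an irreducible component of $A$ which meets $\Phi$. If $g_2(S)=Y$, then $S\cap B\subseteq\Phi$.}

Work on a resolution of $S$. Each connected component $B'$ of the pull-back of $B$ is nef and orthogonal to $B$. By (HI) it is numerically a positive multiple of $B$. One of these components lies over $\Phi$. Hence every summand $M$ of $N$ satisfies $M\cdot B=0$, and so $M\equiv\mu B$ with $\mu\ge0$.

If $\mu>0$, the map ($g_i$ or $h$) which defines $M$ is generically finite on $S$. Otherwise $g_2$ would take its fibres to $F$-trivial curves covering a dense subset of $Y$.

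For $M=h^*H$, generic finiteness would give $M^2>0$, whereas $B^2=0$. So $\mu=0$, and $h$ is constant on $S$ with value $t$.

Now let $M=g_i^*F$. If $\mu=0$, then $g_i(S)\subseteq F$, because $g_i(S)$ meets $F$. If $\mu>0$, then $g_{i*}B'$ is numerically a positive multiple of $F$, so it has support $F$ by the Lemma of \ref{constr}. Thus $g_i(B')$ is connected, meets $F$, and consists of $F$-trivial curves. So it lies in $F$. This proves the claim.

\medskip
Consequently an irreducible component $S$ of $A$ which meets $\Phi$ is of one of three types:

(a) $g_2(S)\subseteq F$, and then $S\subseteq\Phi$;

(b) $g_2(S)=Y$, and then $S\cap B\subseteq\Phi$;

(c) $g_2(S)$ is a curve which meets $F$ in a finite set.

\medskip
Claim 3. {\em $\lambda(\Delta_j)=\lambda(F_j\times y)+\lambda(y\times F_j)$.}

Take $y\in F_j$. Write the divisor $g_1^*F_j$ near $\Phi$ as $\sum m_SS$, with $m_S>0$. Let $\gamma_S$ be the push-forward under $G$ of $g_2^*F_j\cdot[S\cap W^0]$. It is a divisor class on the smooth surface $F_j\times F_j$. For any divisor $\alpha$ on this surface,
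$$\lambda(\alpha)=\sum_S m_S\,(\gamma_S\cdot\alpha).$$
In types (a) and (b) nothing is lost by restricting to $W^0$. So $\gamma_S$ is the restriction to $F_j\times F_j$ of the divisor $G_*[S]$ on $F_j\times Y$. Since the Albanese variety of $Y$ is trivial, $\Pic(F_j\times Y)=\Pic(F_j)\oplus\Pic(Y)$. In type (c), $\gamma_S$ is supported on finitely many curves $F_j\times y'$. In every case $\gamma_S$ is numerically a combination of $F_j\times y$ and $y\times F_j$. Both are orthogonal to $\Delta_j-F_j\times y-y\times F_j$, and the claim follows.

\medskip
Claim 4. {\em Some irreducible component $S$ of $A$ meets $\Phi$, does not lie in $\Phi$, and has $\dim G(S)=2$.}

Let $W\to W'\to Y\times Y$ be the Stein factorisation of $G$. Then $\dim W'=3$, the set $\Phi$ is the full preimage of a closed $\Phi'\subset W'$, and $A$ is the pull-back of a Cartier divisor $A'$. By Lemma 1, applied to $g_1$, the set $\Phi$ contains no connected component of $A$. So some irreducible component of $A'$ meets $\Phi'$ and does not lie in it. This component is a surface finite over $Y\times Y$. Let $S$ be a component of $A$ which maps onto it.

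\medskip
Claim 5. {\em $\lambda(F\times y)+\lambda(y\times F)>0$.}

The number $\lambda(F\times y)$ is a sum, with positive coefficients, over the components $S$ of $A$ which meet $\Phi$. The term of $S$ is the degree of the refined product of $S\cap W^0$ with $y$ along $g_2$. In types (a) and (b) this is the degree of $S$ over $Y$, which is respectively zero and positive. In type (c) it is zero for general $y\in F$. So $\lambda(F\times y)\ge0$, with strict inequality if type (b) occurs.

For any $j$ and $y\in F_j$ we have, in the notation of Claim 3,
$$\lambda(y\times F)=\sum_S m_S\deg\big(g_1^*\OO_{F_j}(y)\cdot B\cdot[S\cap W^0]\big).$$
Terms of type (a) vanish, because $B$ is numerically trivial on $\Phi$. In the other terms $B\cdot[S\cap W^0]$ is an effective cycle on $\Phi$, so these terms are nonnegative.

It remains to consider the case when the component $S$ of Claim 4 is of type (c). Then $G(S)=F_j\times C$ for some $j$ and some curve $C$. On the normalisation of $S$, the preimage of $\Phi$ is a nonempty union of fibres of the Stein factorisation of the map to $C$. Each such fibre maps onto $F_j$. So the term of $S$ in the last formula is positive. This proves the claim.

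\medskip
By Claim 3, $\sum n_j\lambda(\Delta_j)=\lambda(F\times y)+\lambda(y\times F)$. So Claims 1 and 5 contradict each other.\qed
\epk

\bpk\label{ps} {\bf Proposition} {\em Let $X=Y'/F$ be as in \ref{constr}, and suppose that $Y'\setminus F$ is presmooth (for instance, smooth). Then $X$ is a Zariski geometry, and so is $X\times V$ for every smooth variety $V$. The point $\infty$ is not classical.}

\pf Say that a closed subset $T_0$ of an algebraic space $T$ has {\em height at most $c$} if its preimage under any morphism from a variety has no component of codimension greater than $c$. This holds for a set locally defined by $c$ equations. It also holds for the diagonal of a presmooth algebraic space of dimension $c$: use (E), and apply (PS) to the graph of the morphism.

\medskip
Claim. {\em Let $Z\subseteq X^n\times T$ be irreducible and closed. Let $\Sigma$ be either $\{x_1=x_2\}$, with $c=2$, or $X^n\times T_0$, with $T_0$ of height at most $c$. Then every component $P$ of $Z\cap\Sigma$ has dimension at least $\dim Z-c$.}

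The question is local at a general point of $P$. A coordinate which is not identically $\infty$ on $P$ ranges there over $Y'\setminus F$, and we move it into $T$. If $x_1$ and $x_2$ are moved, a set $\Sigma$ of the first kind becomes one of the second kind. Thus $P\subseteq\{\infty\}^n\times T$. Passing to an \'etale neighbourhood, and to components of the preimages of $Z$ and $P$, we may assume that $T$ is affine. Delete the coordinates which are identically $\infty$ on $Z$. The condition $x_1=x_2$ then survives, becomes vacuous, or takes the form $x_1=\infty$.

Near $\{\infty\}^n\times T$, the set $Z$ is now the birational image of a closed subvariety $W_0\subseteq Y^n\times T$, no projection of which lies in $F$. Let $e=\dim P$, and choose $\tau:T\to\A^e$ generically finite on $P$. Let $(\infty,\dots,\infty,t)$ be a general point of $P$. It is isolated in its fibre of $\tau$ on $Z\cap\Sigma$. Choose a component of the corresponding fibre of $W_0$ which meets $F^n\times\{t\}$, and let $W$ be its closure in $Y^n\times\PP^r$.

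Since the fibre is general, $\dim W=\dim Z-e$ and $W$ is as in \ref{key}. Moreover $\Phi$ is open in the preimage of $\Sigma$. We must show that $\dim W\le c$.

For $x_1=x_2$ this is Lemma 2 of \ref{key}. For $x_1=\infty$, Lemma 1 shows that $g_1$ is generically finite, so $\dim W\le2$. For $X^n\times T_0$, Lemma 1 shows that $h$ is generically finite. In the Stein factorisation of $h$, the set $\Phi$ is contracted to isolated points of the preimage of $T_0$. So $\dim W\le c$. This proves the claim.

\medskip
The Claim gives (PS) for $X$ and for $X\times V$.

For (AF), let $Z$ be irreducible and closed, let $z\in Z$, and put $e=\dim Z-\dim\pr Z$. Write $Z$ as the image of a variety. This provides a smooth curve $C$ and a map $C\to Z$ whose image contains $z$ and meets the open stratum of $Z$. In that stratum all components of fibres have dimension at least $e$. So the pull-back of $Z$ along $C\to\pr Z$ has a component of dimension at least $e+1$ containing the tautological section. Apply the Claim to this component and to a point of $C$ over $z$. It follows that the fibre of $Z$ through $z$ has dimension at least $e$ at $z$.

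Finally, suppose $\infty$ is classical. Take $Z\subseteq X\times U^m$ as in \ref{class}, with $U\subseteq Y\setminus F$ affine. It gives a smooth projective surface $S$ with generically finite maps $g:S\to Y$ and $h:S\to\PP^r$. Since the fibre of $Z$ over $\infty$ is finite and nonempty, $h$ contracts a connected component of $g^*F$. This component has self-intersection zero and is orthogonal to $h^*H$, while $(h^*H)^2>0$. This contradicts the Hodge index theorem.\qed

\hd{Proof of Theorem \ref{main}} Take the nine-point surface $Y$, and the geometry $(Y/F)\times\PP^{d-2}$. It is complete and very ample by \ref{quot}. If it were an algebraic space, so would be its closed subset $Y/F$, and $\infty$ would be classical. The Remark in \ref{class} excludes compact complex spaces.\qed
\epk

\section{The classification}

Call a Zariski geometry $X$ {\bf Moishezon} if

\smallskip
(M1) a nonempty open subset $U$, with the induced topologies and dimension, is isomorphic to a variety;

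(M2) any two points lie on a curve;

(EU) no irreducible closed set is a countable union of proper closed subsets.

\smallskip
Very ample geometries satisfy (M2) by definition, and (M1) by [HZ0], section 1. The uncountability axiom (EU) is part of the definition of a Zariski geometry in [Z0]. In this section $X$ is Moishezon of dimension $d\ge1$, and $U$ is smooth and affine.

\bpk\label{param} {\bf Varieties as parameter spaces.}
We first define topologies on $X^n\times V$ for smooth varieties $V$.

Suppose that $V$ is locally closed in $U^m$. Then $X^n\times V$ has the induced topology. A regular function on $V$ cuts an irreducible set $Z$ in codimension at most one. Indeed, its zero set is locally the trace of hypersurfaces $D$ of $U^m$, and we apply (PS) $m$ times to $Z\times D$. The diagonal of $V$ is locally given by $\dim V$ equations. So $P=X^n\times V$ is presmooth, in the sense that equating two $P$-coordinates on an irreducible locally closed set lowers dimension by at most $\dim P$.

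\hd{Lemma 1} {\em Let $P$ and $P'$ be two such spaces. Let $Q\subseteq P\times P'$ be irreducible and locally closed, with finite fibres over $P$ and with $\dim Q=\dim P$. Then $Q\to P$ is open. If it is injective on a nonempty open set, it is an open embedding.}

\pf Let $S\subseteq P$ be irreducible and closed. By presmoothness, applied to $Q\times S$, each component of the preimage of $S$ has dimension at least $\dim S$. So it dominates $S$. Hence, if the image of $Q$ meets $S$, it contains a dense open subset of $S$. Taking for $S$ the components of the closure of its complement, we see that the image is open. The same applies to open subsets of $Q$.

Likewise every component of $Q\times_PQ$ has dimension at least $\dim Q$, so it dominates both factors. Under the last hypothesis it must be the diagonal.\qed

Apply the lemma to graphs. It shows that a morphism $V'\to V$ between such varieties induces a continuous map $X^n\times V'\to X^n\times V$, which is open if the morphism is \'etale.

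By (E), an arbitrary smooth variety $V$ is covered by finitely many \'etale charts $V'\to V$ with $V'\subseteq U^m$. Call a subset of $X^n\times V$ closed if its pull-back to every chart is closed. Components of fibre products of charts are again charts. It follows that the chart maps are open, that morphisms of smooth varieties induce continuous maps, and that closed embeddings induce closed embeddings. The chart maps also have finite fibres. So dimension, constructibility of projections, (SI), (AF) and presmoothness pass from the charts to $X^n\times V$. Thus Lemma 1 holds for all these spaces. For a singular $Y\subseteq\PP^r$ we give $X^n\times Y$ the induced topology.

\hd{Lemma 2} {\em For $P=X^n\times V$, the projection $P\times\PP^r\to P$ is closed.}

\pf Let $Q\subseteq P\times\PP^r$ be irreducible and closed, and let $S$ be the closure of its image. Let $\hat Q$ be the closure in $P\times\A^{r+1}$ of the preimage of $Q$ in $P\times(\A^{r+1}\setminus0)$. It is irreducible, has dimension $\dim Q+1>\dim S$, and contains $S\times\{0\}$. By (AF) its fibre over any point of $S$ has positive dimension, and so contains a nonzero vector.\qed
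\epk

\bpk\label{codim}
\bt\label{one}
A Moishezon Zariski geometry is isomorphic, outside a closed subset of codimension at least two, to a smooth quasi-projective variety.
\et

\pf Let $Y_1$ be a projective closure of $U$ whose boundary is a hyperplane section. Consider smooth projective families of connected curves $\CC\to T$ over smooth varieties, with a morphism $\CC\to Y_1$ which sends no fibre into the boundary. By the existence of Hilbert schemes, countably many such families contain the normalisations of all curves of $Y_1$ which meet $U$.

For such a family let $\CC_U$ be the preimage of $U$. Let $Q\subseteq X\times\CC$ be the closure of the graph of $\CC_U\to U$. The part of $Q$ outside this graph has dimension at most $\dim T$. So the points of $\CC$ over which $Q$ has infinite fibre do not dominate $T$. Stratifying $T$, we may assume that there are no such points. By Lemma 1 of \ref{param}, $Q$ is then the graph of a continuous map $\psi:\CC^0\to X$, where $\CC^0\subseteq\CC$ is open, and $\psi\inv(U)=\CC_U$. By Lemma 2 of \ref{param}, the image of $\psi$ contains the closure in $X$ of each curve of the family. So by (M2) these countably many images cover $X$.

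Let $S$ be a component of $X\setminus U$ of dimension $d-1$. By (EU), for one of the families, a component $\sigma$ of the divisor $\CC^0\setminus\CC_U$ has dense image in $S$. The closure of $\psi(\CC^0)$ is irreducible and properly contains $S$, so it is $X$. Thus $k(U)\subseteq k(\CC)$.

The order of vanishing along $\sigma$ restricts to a discrete valuation of $k(U)$. It is nontrivial, since it has no centre on $U$. Its residue field has transcendence degree at least $(\dim\CC-1)-(\dim\CC-d)=d-1$. By Zariski's theorem ([KM], Lemma 2.45), its centre becomes a divisor after finitely many blow-ups. So we can choose a normal projective $Y\supseteq U$ on which each of these valuations, one for each $S$, is centred on a divisor $D_S$.

Let $\Gamma\subseteq X\times Y$ be the closure of the diagonal of $U$, and let $\partial\Gamma$ be the complement of this diagonal in $\Gamma$. Then $\dim\partial\Gamma\le d-1$. The map from $\CC$ to $X\times Y$ is defined at a general point of $\sigma$ and sends it into $\partial\Gamma$. So $\partial\Gamma$ has a component $\Gamma_S$ which dominates both $S$ and $D_S$.

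By Lemma 2 of \ref{param}, $\Gamma\to X$ is closed and surjective. Its fibres are finite outside a closed subset of $X$ of codimension at least two, and there it is injective by Lemma 1. In particular $\Gamma_S$ is the only component of $\partial\Gamma$ dominating $S$. Now remove also from $X$ the closure of the image of those points of $\Gamma$ which lie over singular points of $Y$ or in infinite fibres of $\Gamma\to Y$. This set again has codimension at least two. Over the remaining open set $X'$, Lemma 1, applied to the powers of $\Gamma$, shows that $\Gamma$ is the graph of an isomorphism of $X'$ with a smooth open subset of $Y$.\qed
\epk

\bpk\label{surf}
\bt\label{two}
A Moishezon Zariski geometry of dimension two is isomorphic either to

(i) a normal presmooth algebraic space, or to

(ii) a quotient $Y'/F$ as in \ref{constr}, with $F$ parabolic and $Y'\setminus F$ presmooth.

Conversely, over an uncountable field every quotient in (ii) is a Moishezon Zariski geometry, and none is an algebraic space.
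\et

\pf The converse follows from \ref{ps}; conditions (M1), (M2) and (EU) are inherited from $Y'$.

Let $X$ be given. In the proof of Theorem \ref{one} we may take $Y$ smooth. An infinite fibre of $\Gamma\to Y$ would contain $S\times\{y\}$ for a curve $S\subseteq X\setminus U$. This is excluded by the uniqueness of $\Gamma_S$. So $\Gamma$ is the graph of a surjection $f:Y^0\to X$, where $Y^0\subseteq Y$ is open. By the two lemmas of \ref{param}, the maps $f^n$ are continuous and closed. Hence each $X^n$ has the quotient topology. The fibres of $f$ are closed in $Y$, and they are single points outside a finite set $\Sigma\subset X$.

Fix $a\in\Sigma$ and put $E=f\inv(a)$.

\medskip
Claim 1. {\em Let $D\subset Y\times Y$ be an irreducible hypersurface which dominates both factors and meets the diagonal only inside $E\times E$. Then $D$ is disjoint from $E\times E$.}

The image of $D\cap(Y^0)^2$ in $X^2$ is closed and irreducible of dimension three. It meets the diagonal of $X^2$ only over $\Sigma$. By (PS) it does not meet it at all.

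\medskip
Claim 2. {\em Every regular function on $Y\setminus E$ is constant.}

Suppose $\varphi$ is not. Let $D$ be the closure of a component of $\{\varphi(y)=\varphi(y')+1\}$ on which $\varphi(y)$ is not constant. It satisfies the hypotheses of Claim 1. Some curve in $D$ has a place at which $\varphi(y)$, and hence also $\varphi(y')$, has a pole. The centre of this place lies in $D\cap(E\times E)$, a contradiction.

\medskip
Claim 3. {\em The Albanese map $\alpha$ of $Y$ is constant on $E$.}

Suppose $\alpha(y_0)\ne\alpha(y_0')$ with $y_0,y_0'\in E$. Choose a hypersurface $H$ of the Albanese variety which contains $\alpha(y_0)-\alpha(y_0')$ but not $0$. Let $D$ be a component of $\{\alpha(y)-\alpha(y')\in H\}$ through $(y_0,y_0')$. It is a hypersurface disjoint from the diagonal, so it dominates both factors. This contradicts Claim 1.

\medskip
Claim 4. {\em A one-dimensional connected component of $E$ whose intersection matrix is not negative definite supports a parabolic divisor. Among all the fibres of $f$ there is at most one such component.}

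If a divisor supported on the component had positive square, so would an effective one. Riemann--Roch would then contradict Claim 2. So the matrix is negative semidefinite and degenerate. As the component is connected, the kernel is spanned by an effective divisor $F$ with full support. This is condition 1 of \ref{constr}, and condition 2 follows from Claim 2.

Let $H$ be ample on the Albanese variety. By Claim 3 and (HI), $\alpha^*H\equiv\mu F$, so $\dim\alpha(Y)\le1$. Suppose $\alpha(Y)$ is a curve. Then $F$ lies in a fibre of the Stein factorisation $Y\to C$. Since $F^2=0$, it has the same support as that fibre. Functions on $C$ with a single pole now contradict Claim 2. So $\alpha$ is constant, which is condition 3.

A second such divisor would be disjoint from $F$, and numerically proportional to $F$ by (HI). The Lemma of \ref{constr} forbids this.

\medskip
Claim 5. {\em $E$ is connected.}

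Suppose not. By Claim 4, some connected component $E'$ is a point or is negative definite. By Artin's theorem [A3], a connected negative definite curve can be contracted to a normal point of an algebraic space. In either case we obtain an \'etale neighbourhood $\pi:\tilde V\to Y^0$ of $E'$ and a projective birational morphism $\tilde V\to V$ onto a closed surface $V\subseteq\A^r$, whose fibre over some $v\in V$ is $E'$. Shrinking $V$, we may assume that the preimage of $\Sigma$ in $\tilde V$ is just this fibre.

Take $c_0\in E\setminus E'$, and a smooth locally closed curve $C\subset Y^0$ through $c_0$ which meets $U$. Let $Z$ be the image of $\tilde V\times C$ in $X\times X\times\A^r\times C$. It is irreducible of dimension three, and it is closed by Lemma 2 of \ref{param}. Its intersection with $\{x_1=x_2\}$ is the union of a finite set and the closed image of $\{(y,c):\pi(y)=c\}$. The point $(a,a,v,c_0)$ belongs to the intersection but not to this image. So it is isolated, contradicting presmoothness.

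\medskip
Let $Y'$ be obtained from $Y^0$ by contracting the negative definite fibres of $f$. By Claims 4 and 5, either $X\cong Y'$ or $X\cong Y'/F$ with $F$ parabolic. In the second case $Y'\setminus F$ is open in $X$, and so is presmooth.\qed

\hd{Corollary} {\em A Moishezon Zariski surface has at most one non-classical point. If a smooth projective model of it has nontrivial Albanese variety, it is an algebraic space.}
\epk

\section{Examples definable in the reals}

Over $\C$, the surfaces of Theorem \ref{two} have a Euclidean quotient topology. It is that of a manifold only for smooth algebraic surfaces. Indeed, the link of $\infty$ has positive first Betti number, and the link of a normal singular point is not simply connected [Mu]. We now show that there are non-classical geometries on manifolds if we pass to dimension three, or drop very ampleness.

\bpk\label{three} {\bf A threefold.}
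\bt\label{thr}
There is a complete very ample Zariski geometry $X$ of dimension three over $\C$ such that

(i) $X$ is isomorphic neither to an algebraic space nor to a compact complex space;

(ii) the general reductions of $X$ to positive characteristic are isomorphic to presmooth projective varieties;

(iii) $X$ is a compact semialgebraic set, its Zariski closed sets are closed and semialgebraic, and $X$ is homeomorphic to a smooth closed $6$-manifold.
\et

\hd{The construction}

Let $S'$ be a normal projective surface whose only singular point $o$ is \'etale locally $x^2+y^3+z^{13}=0$. Let $\rho:S\to S'$ be a resolution whose exceptional curve $F=\bigcup F_j$ has simple normal crossings. Let $S^h$ be the base change of $S$ to the henselisation of $S'$ at $o$. The link of $o$ is the homology sphere $\Sigma(2,3,13)$, so $F$ is a tree of rational curves.

The singularity is not rational. So the line bundles on the formal completion of $S$ along $F$ which are trivial on $F$ form a nonzero complex vector space, namely $(R^1\rho_*\OO_S)_o$. By Artin approximation ([A2], Theorem 3.5), each of them agrees to any given order with a line bundle on $S^h$. Hence some line bundle $M$ on $S^h$ is trivial on $F$ and has infinite order. Replacing $S'$ by a compactification of an \'etale neighbourhood of $o$, we may assume that $M$ is defined on $S$.

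Put $Y=\PP(\OO_S\oplus M)$. The part of $Y$ over $F$ is $F\times\PP^1$. Let $X$ be the quotient of $Y$, as in \ref{quot}, along the projection $F\times\PP^1\to B=\PP^1$. It is complete and satisfies the condition of very ampleness.

\hd{Lemma 1} {\em In any characteristic, let $S'$ be a normal surface with one singular point $o$, resolved by a tree $F$ of smooth rational curves. Then the diagonal of $S'\times S'$ has height at most two, in the sense of \ref{ps}.}

\pf Otherwise, after cutting by hyperplanes, we find a threefold mapping to $S'\times S'$ in which the preimage of the diagonal has an isolated point. This point lies over $(o,o)$, and the map is quasi-finite there. So the henselisation of $S'\times S'$ at $(o,o)$ contains a prime divisor which meets the diagonal only in the closed point. Let $D$ be its strict transform in the corresponding base change of $S\times S$. Then $D$ meets $F\times F$.

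The degree $a_j$ of $D$ on $F_j\times y$ does not depend on $y\in S^h$. It is nonnegative, since $D$ does not contain $F_j\times S^h$. The same holds for the degree $b_j$ on $y\times F_j$. As $F_j\cong\PP^1$, the degree of $D$ on the diagonal of $F_j\times F_j$ is $a_j+b_j$.

So the restriction of $D$ to the diagonal copy of $S^h$ is an effective divisor, supported on $F$, of nonnegative degree on every $F_j$. By negative definiteness it is zero. Thus all $a_j$ and $b_j$ vanish, and $D$ misses the diagonal. Being numerically trivial on each $F_i\times F_j$, the divisor $D$ either contains this surface or misses it. Since $F\times F$ is connected, $D$ misses it altogether, a contradiction.\qed

\hd{Lemma 2} {\em Statement (ii) holds, and $X$ is a Zariski geometry.}

\pf Spread the data out over a finitely generated subring $R$ of $\C$. Repeat the construction over the algebraic closure of the residue field of a general maximal ideal of $R$, of characteristic $p$. Call the result $X_p$.

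For each thickening $F'$ of $F$, the kernel of $\Pic(F')\to\Pic(F)$ is now killed by a power of $p$. Since $F$ is negative definite, a line bundle trivial on a sufficiently large thickening is trivial on the formal completion, and so descends to $S'$ [A1]. Hence $M^q\cong\rho^*L$ for a power $q$ of $p$ and a line bundle $L$ on $S'$. The fibrewise $q$-th power gives a proper surjection
$$\PP(\OO_S\oplus M)\to\PP(\OO_S\oplus M^q)\to\PP(\OO_{S'}\oplus L),$$
whose fibres are exactly those of $Y\to X_p$. So $X_p$ is isomorphic to the projective variety $\PP(\OO_{S'}\oplus L)$. This variety is locally $S'\times\PP^1$, and is presmooth by Lemma 1.

A failure of (PS) or (AF) in $X$ is witnessed by finitely many irreducible subvarieties of powers of $Y$, together with the dimensions of their images and the Boolean relations between these images. After enlarging $R$, all of this is preserved by a general reduction. So there is no such failure.\qed

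\hd{Lemma 3} {\em A point $b\in B\setminus\{0,\infty\}$ is not classical.}

\pf Suppose $Z\subseteq X\times U^m$ is as in \ref{class}, with $U\subseteq X\setminus B$ affine and $(b,u)\in Z$. Let $W$ be the normalisation of the closure in $Y\times U^m$ of the part of $Z$ over $X\setminus B$. Let $W\to W'\to U^m$ be the Stein factorisation. Since $(b,u)$ is isolated in its fibre over $U^m$, there is $w\in W'$ whose whole fibre in $W$ maps to $(b,u)$.

Replace $W'$ by a small affine neighbourhood of $w$, and $W$ by its preimage. Then $W$ maps into $Z$, and $W\to S'$ factors through $W'$. The image of $W$ in $Y$ avoids the sections $0$ and $\infty$, so the pull-back of $M$ to $W$ is trivial.

The fibres of $W\to W'$ are connected and have finite images in $Z$. So we get a constructible map $W'\to X$ with finite fibres. Hence the fibre of $W'\to S'$ over $o$ has dimension at most $\dim B=1$. Away from this fibre $W\to W'$ has finite fibres, and so is an isomorphism.

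Choose an irreducible surface in $W'$ through $w$ on which $w$ is isolated in the fibre over $o$. The henselisation of its normalisation at a point over $w$ is finite, of some degree $\delta$, over the henselisation of $S'$ at $o$. The bundle $M$ becomes trivial on its punctured spectrum. Taking norms, we see that $M^\delta$ is trivial on $S^h\setminus F$. So $M^\delta=\OO(D)$ on $S^h$, with $D$ supported on $F$. Since $D$ has degree zero on every $F_j$, it is zero. This contradicts the choice of $M$.\qed

\hd{Proof of Theorem \ref{thr}} Statement (i) follows from Lemma 3 and \ref{class}, and (ii) from Lemma 2. The quotient of a compact semialgebraic set by a closed semialgebraic equivalence relation is semialgebraic ([vdD], chapter 10). This gives the first two assertions of (iii).

Being trivial on $F$, the bundle $M$ descends to a topological line bundle on $S'$, and $X$ is the associated bundle of $2$-spheres. Near $o$, the space $S'$ is the cone on $\Sigma(2,3,13)$. By the double suspension theorem of Cannon and Edwards [C], the product of $\R$ with the open cone on a homology sphere is a topological manifold. So $X$ is a topological manifold.

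The sphere $\Sigma(2,3,13)$ bounds a compact contractible smooth $4$-manifold [AK]. Glue it in place of the cone. We get a smooth closed $4$-manifold with a cell-like map to $S'$. Pulling back the sphere bundle gives a smooth closed $6$-manifold with a cell-like map onto $X$. A cell-like map between closed topological manifolds of the same dimension, at least five, is a limit of homeomorphisms [S].\qed

\hd{Remark} The proof of Lemma 2 shows more. Any first-order statement about finitely many closed relations of $X$ is also true of closed relations in a presmooth projective variety, with dimensions and irreducibility preserved.
\epk

\bpk\label{gauge} {\bf The gauge field as a Zariski geometry.}
Theorem \ref{thr} does not provide a definable smooth atlas. The next example has one.

\bt
There is a complete Zariski geometry of dimension two whose universe is a compact real analytic manifold and whose closed sets are real analytic, so that it is definable in $\R_{an}$. It is not interpretable in an algebraically closed field, and is not isomorphic to a compact complex space.
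\et

\hd{The construction}

Let $X$ be the quotient of $\R^2\times\PP^1(\C)$ by the following action of $\Z^2$:
$$(m,n)(x,y,w)=(x+m,\ y+n,\ e^{2\pi inx}w).$$
It is a real analytic $\PP^1$-bundle $p:X\to E$ over the elliptic curve $E=\C/\Z[i]$, and $\C^*$ acts on the fibres. Choose irrational real numbers $a,b$ with $ab\notin\Z$. The maps
$$u(x,y,w)=(x+a,\ y,\ e^{2\pi iay}w),\qquad v(x,y,w)=(x,\ y+b,\ w)$$
are given by the same formulas as the parallel transports in the classical limit of [Z2], section 4. They commute with $\Z^2$, so they act on $X$. They satisfy $uv=q\,vu$, where $q=e^{2\pi iab}\ne1$.

The points $a$ and $ib$ generate a subgroup $G\cong\Z^2$ of $E$. Lift $\gamma=ma+inb\in G$ to $\tilde\gamma=u^mv^n$. Then $\tilde\gamma\tilde\gamma'$ differs from the lift of $\gamma+\gamma'$ by a constant factor.

Let $V\subseteq E^n$ be a closed subvariety, with coordinates $e_1,\dots,e_n$. Call an index $j$ {\em fixed} if $e_j$ is constant on $V$. Call two other indices $j,l$ {\em linked} if $e_l-e_j$ is constant on $V$ and belongs to $G$. For each fixed index choose a coordinate $w$ on the corresponding fibre, compatible with the action of $\C^*$. In each class of linked indices select one index $j$. Over each point of $V$ choose such a coordinate on $p\inv(e_j)$, and transport it to the other indices of the class by the maps $\tilde\gamma$.

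This identifies $p\inv(V)$ with $V\times(\PP^1)^n$. Let $T_V\subseteq(\C^*)^n$ be the torus which has one factor for each class, acting diagonally on that class. Other choices change the identification by a constant element of $(\C^*)^n$ and, over each point of $V$, by an element of $T_V$. So the $T_V$-invariant closed algebraic subsets of $V\times(\PP^1)^n$ give a well-defined family of subsets of $X^n$. We call them {\em basic over $V$}. The closed sets are the finite unions of basic sets.

\pf Basic sets are real analytic, since locally the coordinates can be chosen analytically.

If $V'\subseteq V$, then $T_{V'}\subseteq T_V$, and coordinates chosen for $V'$ are admissible for $V$ after multiplication by constants. So a basic set over $V$ restricts to a basic set over $V'$, given by the same equations. Hence finite intersections of closed sets are closed. Points and diagonals are basic, and so are projections of basic sets and their products with $X$.

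The tori are connected. So every closed set is a finite union of basic sets which are irreducible varieties dominating their bases. A proper closed subset of such a set has smaller algebraic dimension. Thus the topologies are Noetherian, these sets are the irreducible ones, and (SI) holds. The fibres of a projection are those of an algebraic morphism, which gives (AF). To intersect with $\{x_1=x_2\}$, we first impose $e_1=e_2$. Then, over each component of the new base, we impose one equation $w_1=cw_2$. Each step has codimension at most one, which gives (PS).

The field $\C$, realised in a fixed fibre, is definable in $X$. So are the curve $E$, realised as the zero section, all algebraic relations between $\C$ and $E$, the action of $\C^*$, and the maps $u$ and $v$.

Suppose $X$ is interpretable in an algebraically closed field. That field is definably isomorphic to $\C$ by [P], Theorem 4.15. By Hilbert's Theorem 90, the $\C^*$-torsor $\{w\ne0,\infty\}$ then has a definable section $s$ over a dense open subset of $E$. Write
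$$u\,s(e)=\varphi(e)\,s(e+a),\qquad v\,s(e)=\psi(e)\,s(e+ib),$$
with rational functions $\varphi,\psi$. Then
$$\psi(e)\,\varphi(e+ib)=q\,\varphi(e)\,\psi(e+a).\eqno(*)$$
The divisors on $E$ form a free module over $\Z[G]=\Z[\tau_1^{\pm1},\tau_2^{\pm1}]$, where $\tau_1$ and $\tau_2$ are the pull-backs by the two translations. By $(*)$, $(\tau_2-1)\,{\rm div}\,\varphi=(\tau_1-1)\,{\rm div}\,\psi$. So there is a divisor $D$ with
$${\rm div}\,\varphi=(\tau_1-1)D,\qquad{\rm div}\,\psi=(\tau_2-1)D.$$
As $a$ has infinite order in $E$, Abel's theorem gives $\deg D=0$. So $D$ is the divisor of a meromorphic function $\theta$ on $\C$ which the lattice multiplies by constants. Then $\varphi$ and $\psi$ are constant multiples of $\theta(e+a)/\theta(e)$ and $\theta(e+ib)/\theta(e)$. Substituting in $(*)$ gives $q=1$, a contradiction.

Finally, suppose $X$ is isomorphic to a compact complex space. By the fact on fields quoted in \ref{class}, $E$ and the fibres of $p$ are complex curves. So the space is a surface with a meromorphic map onto a curve and a section of this map. Such a surface is Moishezon, hence interpretable in $\C$, which we have excluded.\qed

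\hd{Problem} (i) Is every Moishezon Zariski geometry the quotient of a variety by a proper equivalence relation?

(ii) Suppose a Moishezon Zariski geometry is definable in the reals as a manifold with a definable atlas. Is it an algebraic space?
\epk

\section*{References}

\noindent[A1] M. Artin, {\em Some numerical criteria for contractability of curves on algebraic surfaces}, Amer. J. Math. 84 (1962), 485--496.\smallskip

\noindent[A2] M. Artin, {\em Algebraic approximation of structures over complete local rings}, Publ. Math. IHES 36 (1969), 23--58.\smallskip

\noindent[A3] M. Artin, {\em Algebraization of formal moduli II. Existence of modifications}, Ann. of Math. 91 (1970), 88--135.\smallskip

\noindent[AK] S. Akbulut and R. Kirby, {\em Mazur manifolds}, Michigan Math. J. 26 (1979), 259--284.\smallskip

\noindent[BPW] A. Bodzenta, T. Pe{\l}ka and D. Wei{\ss}mann, {\em Saturation of algebraic surfaces}, arXiv:2601.20621.\smallskip

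\noindent[C] J. W. Cannon, {\em Shrinking cell-like decompositions of manifolds. Codimension three}, Ann. of Math. 110 (1979), 83--112.\smallskip

\noindent[CH] B. Castle and A. Hasson, {\em Very ampleness in strongly minimal sets}, arXiv:2212.03774.\smallskip

\noindent[vdD] L. van den Dries, {\bf Tame topology and o-minimal structures}, Cambridge University Press, 1998.\smallskip

\noindent[Fj] A. Fujiki, {\em On the blowing down of analytic spaces}, Publ. RIMS 10 (1975), 473--507.\smallskip

\noindent[Fu] W. Fulton, {\bf Intersection theory}, 2nd ed., Springer, 1998.\smallskip

\noindent[HZ0] E. Hrushovski and B. Zilber, {\em Zariski geometries}, Bull. AMS 28 (1993), 315--323.\smallskip

\noindent[HZ] E. Hrushovski and B. Zilber, {\em Zariski geometries}, J. AMS 9 (1996), 1--56.\smallskip

\noindent[K] S. Keel, {\em Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. 149 (1999), 253--286.\smallskip

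\noindent[Ks] L. Kessler, {\em Holomorphic shadows in the eyes of model theory}, arXiv:0810.4294.\smallskip

\noindent[KM] J. Koll\'ar and S. Mori, {\bf Birational geometry of algebraic varieties}, Cambridge University Press, 1998.\smallskip

\noindent[Mo] R. Moosa, {\em The model theory of compact complex spaces}, in Logic Colloquium '01, Lecture Notes in Logic 20, 2005.\smallskip

\noindent[Mu] D. Mumford, {\em The topology of normal singularities of an algebraic surface and a criterion for simplicity}, Publ. Math. IHES 9 (1961), 5--22.\smallskip

\noindent[P] B. Poizat, {\bf Stable groups}, AMS, 2001.\smallskip

\noindent[S] L. Siebenmann, {\em Approximating cellular maps by homeomorphisms}, Topology 11 (1972), 271--294.\smallskip

\noindent[T] B. Totaro, {\em The topology of smooth divisors and the arithmetic of abelian varieties}, Michigan Math. J. 48 (2000), 611--624.\smallskip

\noindent[Z0] B. Zilber, {\bf Zariski geometries: geometry from the logician's point of view}, Cambridge University Press, 2010.\smallskip

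\noindent[Z1] B. Zilber, {\em A class of quantum Zariski geometries}, in Model theory with applications to algebra and analysis, vol.\ 1, Cambridge University Press, 2008.\smallskip

\noindent[Z2] B. Zilber, {\em Non-commutative Zariski geometries and their classical limit}, arXiv preprint, July 2007.

\end{document}
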